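\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vd}{\mathbf{d}}
\newcommand{\vx}{\mathbf{x}}

\title{On the number of finite groups of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(n)$ be the number of groups of order $n$. We give an explicit function $\Psi$ of the prime factorisation of $n$ such that $\log f(n)\sim\Psi(n)$ along every sequence on which $f$ grows faster than all powers of $n$. This extends the Higman--Sims theorem from prime powers to arbitrary orders.

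We also obtain an asymptotic formula for $f(n)$ beyond prime powers. Suppose the set of primes dividing $n$ is fixed and all their exponents are large. Then almost all groups of order $n$ are nilpotent if the largest exponent is at most a small multiple of the square of the smallest, and almost none are if it exceeds a large multiple. In particular, for each fixed $k$, almost all groups of order $k^m$ are nilpotent.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Let $n=\prod_p p^{a_p}$, and let $f(n)$ count the groups of order $n$ up to isomorphism. Sums and products over $p$ or $q$ run over primes dividing $n$. For a vector $\vx=(x_q)$ of non-negative integers, and integers $e\geq1$ and $t\geq0$, put
\[
w_\vx(p,e)=\sum_{q\mid p^e-1}x_q\log q,\qquad
W_\vx(p,t)=\max_{e_1+\dots+e_s\leq t}\ \sum_{i=1}^s w_\vx(p,e_i).
\]
Thus $\exp w_\vx(p,e)$ is the number of homomorphisms from $\prod_q\Z_q^{x_q}$ to $\F_{p^e}^\times$. Define
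\[
\Psi(n)=\max\ \sum_p\Big(\tfrac12\,d_p^2\,m_p\log p+W_\vd(p,t_p)\Big),
\]
where the maximum is over all ways of writing each $a_p$ as a sum $d_p+m_p+t_p$ of non-negative integers, and $\vd=(d_p)$.

Our first result holds uniformly in $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for all $n\geq2$ and $0<\epsilon\leq1$,
\[
\big|\log f(n)-\Psi(n)\big|\leq\epsilon\,\Psi(n)+c\,\epsilon^{-12}\log n .
\]
The number of metabelian groups of order $n$ satisfies the same estimate. In particular, $\log f(n)\sim\Psi(n)$ along every sequence with $\log f(n)/\log n\to\infty$.
\end{theorem}

When the primes are fixed, we can describe the typical group. Let $\mu$ and $\nu$ be the largest and the smallest of the exponents $a_p$.

\begin{theorem}\label{thm:nilpotent}
Let $\pi$ be a finite set of primes. There is $c=c(\pi)>0$ such that the following hold for every $n$ whose set of prime divisors is $\pi$.
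\begin{enumerate}
\item[(1)] If $\mu\leq c\nu^2$, then
\[
f(n)=\big(1+O_\pi(2^{-c\nu^2})\big)\prod_pf(p^{a_p}).
\]
That is, all but an $O_\pi(2^{-c\nu^2})$ fraction of the groups of order $n$ are nilpotent.
\item[(2)] If $\nu\geq1/c$ and $\mu\geq\nu^2/c$, then at most a $2^{-c\mu}$ fraction of them are nilpotent.
\end{enumerate}
\end{theorem}

Both results come from a competition between two sources of groups. A chief factor may support many commutator relations inside a Sylow subgroup, or it may carry a new representation of the rest of the group. We show that it cannot do both (Proposition~\ref{prop:trunk}), and that representations by scalars over finite fields are essentially the most numerous (Proposition~\ref{prop:modules}). Insoluble groups are handled using consequences of the classification of finite simple groups.

Theorem~\ref{thm:main} does not determine the exponent when $f(n)$ is polynomial in $n$, and we do not find the best constants in Theorem~\ref{thm:nilpotent}.

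\subsection{Application 1: a two-sided form of Pyber's theorem}

H\"older \cite{Hol95} found a formula for $f(n)$ when $n$ is squarefree, and Dietrich and Jefferies \cite{DJ26} recently extended it to cubefree $n$. At the other extreme, Higman \cite{Hig60} and Sims \cite{Sim65} proved that $\log_pf(p^a)\sim\frac2{27}a^3$. The principal result for general $n$ is the following; see also the monograph \cite{BNV07}.

\begin{theorem}[\cite{Pyb93}]\label{thm:pyber}
At most $n^{O(\mu)}$ groups of order $n$ have prescribed Sylow subgroups. Hence
\[
\prod_pf(p^{a_p})\leq f(n)\leq n^{O(\mu)}\prod_pf(p^{a_p}).
\]
\end{theorem}

This determines $\log f(n)$ asymptotically when $\mu\log n$ is negligible compared with $\sum_pa_p^3\log p$. In general it does not determine the order of magnitude. Theorem~\ref{thm:main} gives the following, where $\va=(a_p)$; the proof is in Section~\ref{subsec:main}.

\begin{corollary}\label{cor:order}
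For all $n\geq2$, the quantity $\log(nf(n))$ lies between two absolute positive multiples of
\[
\sum_pa_p^3\log p+\sum_p\ \max_{1\leq e\leq a_p}\frac{a_p}{e}\,w_\va(p,e).
\]
So $f$ is polynomially bounded on a set of integers exactly when this expression is $O(\log n)$ on that set.
\end{corollary}

As an example, fix $\tau>0$ and let $n$ be $2^a$ times the product of the first $\lfloor\tau a^2\rfloor$ odd primes. Then $\log n=O(a^2\log a)$, and the variables $d_q$ with $q$ odd contribute only $O(\log n)$ to $\Psi(n)$. Theorem~\ref{thm:pyber} places $\log_2f(n)$ between about $\frac2{27}a^3$ and $O(a^3\log a)$. Theorem~\ref{thm:main} gives
\[
\log_2f(n)\sim a^3\max_{0\leq x\leq1}\big(\tfrac12x^2(1-x)+\tau x\big).
\]
The maximising $x$ starts at Higman's value $\frac23$ and reaches $1$ at $\tau=\frac12$. From there on, groups with abelian Sylow subgroups attain the leading term.

\subsection{Application 2: asymptotic formulas beyond prime powers}

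Bl\"aser, Li, Qiao and Rogovskyy \cite{BLQR25} estimated the average number of automorphisms of a bilinear map. They deduced that there are $p^{\frac2{27}a^3-\frac49a^2+O(a)}$ groups of order $p^a$ and Frattini class $2$. Su and Xia \cite{SX26}, and independently Li and Qiao \cite{LQ26}, then proved that almost all groups of order $p^a$ are of this kind, and that almost all groups of order at most $x$ are $2$-groups. Su and Xia also found an asymptotic formula for $f(p^a)$ with $p$ fixed.

The count up to $x$ is dominated by one power of $2$, so it does not describe the typical group of an order such as $30^m$. Nor does Theorem~\ref{thm:pyber}, since its loss of $2^{O(m^2)}$ can outweigh the known rarity of atypical Sylow subgroups. Henn and Priddy \cite{HP94} showed that almost all $p$-groups force $p$-nilpotence, but they count Sylow subgroups, and in a different model. Theorem~\ref{thm:nilpotent} and \cite[Theorems 1.2 and 1.3]{SX26} immediately give the following.

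\begin{corollary}
Fix $k\geq2$. As $m\to\infty$, almost all groups of order $k^m$ are nilpotent of class $2$. If $k$ is squarefree and $3\mid m$, then
\[
f(k^m)\sim k^{\frac2{27}m^3-\frac49m^2+\frac13m-2}\prod_{p\mid k}\prod_{i\geq1}(1-p^{-i})^{-2}.
\]
\end{corollary}

An explicit formula follows in the same way throughout the range of Theorem~\ref{thm:nilpotent}~(1).

\paragraph{Organisation of the paper.} Section~\ref{sec:prep} lists the results we quote and sets up two counting tools. Theorem~\ref{thm:main} is proved in Section~\ref{sec:count}, and Theorem~\ref{thm:nilpotent} in Section~\ref{sec:typical}.

\section{Preliminary}\label{sec:prep}

\paragraph{Notations.} Put $\sigma_i=\sum_pa_p^i\log p$, so $\sigma_1=\log n$. Groups are finite, apart from the free group $F_r$ and certain free products. We write $|G|_p=p^{v_p(G)}$ for the $p$-part of $|G|$. Modules are finite-dimensional over a prime field, $h^i(G,X)=\dim H^i(G,X)$, and $\hom_L(X,Y)=\dim\Hom_L(X,Y)$. The \emph{type} of an abelian chief factor of $G$ is its isomorphism class as a $G$-module. Unless stated otherwise, implied constants are absolute.

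\subsection{Results from the literature}

We use standard facts from \cite{DH92,Hup67} freely. A soluble group $G$ has at most $|G|$ Sylow bases, and every Sylow basis of a subgroup extends to one of $G$. For soluble $G$, the common centraliser of the $p$-chief factors is $O_{p',p}(G)$. For any $G$, the common centraliser of the chief factors inside the generalised Fitting subgroup $F^*(G)$ is the Fitting subgroup $F(G)$.

\begin{theorem}\label{thm:facts}
\begin{enumerate}
\item[(a)] \cite[Chapters 4 and 5]{BNV07} We have $f(p^a)\leq p^{a^3}$ and $f(p^a)\leq p^{\frac2{27}a^3+O(a^{5/2})}$.
\item[(b)] \cite[Theorem 16.6]{BNV07} A group of order $n$ is generated by $\mu+1$ elements.
\item[(c)] A completely reducible subgroup of $\GL(k,p)$ is generated by at most $3k/2$ elements \cite{KR91}. If soluble, it has order at most $p^{9k/4}$ \cite{Pal82,Wol82}. The group $\GL(k,p)$ has $p^{O(k^2)}$ maximal soluble subgroups (\cite{Pyb93}, \cite[Chapter 14]{BNV07}).
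\item[(d)] A non-abelian simple group $T$ is generated by two Sylow $2$-subgroups \cite{Gur86}, and $h^2(T,X)\leq18\dim X$ for every module $X$ \cite{GKKL07}.
\end{enumerate}
\end{theorem}

We also need some familiar consequences of the classification. A non-abelian simple group $T$ is $2$-generated and has $|\Out(T)|=O(\log|T|)$. There are at most two simple groups of each order. For a finite set of primes $\pi$, there are finitely many simple $\pi$-groups.

The next theorem is used only in Section~\ref{sec:typical}.

\begin{theorem}[\cite{BLQR25,LQ26,SX26}]\label{thm:recent}
Fix $p$, and let $a\to\infty$.
\begin{enumerate}
\item[(a)] $\log_pf(p^a)=\frac2{27}a^3-\frac49a^2+O(a)$.
\item[(b)] For fixed $\eta>0$, all but a $p^{-\Omega(a^3)}$ fraction of the groups $P$ of order $p^a$ satisfy $|\dim P/\Phi(P)-\frac23a|\leq\eta a$.
\item[(c)] For all but a $p^{-\Omega(a^2)}$ fraction of them, $\Aut(P)$ acts trivially on $P/\Phi(P)$, and so is a $p$-group.
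\end{enumerate}
\end{theorem}

For (a) and (b), see \cite[Theorem 1.2 and Proposition 3.5]{SX26}. For (c), by (b) and \cite[Theorem 1.3]{SX26} it suffices to consider groups of Frattini class $2$ with about $\frac23a$ generators. These are orbits of pairs consisting of a commutator map and a power map. Almost all pairs occur, and their average stabiliser order is $1+p^{-\Omega(a^2)}$ \cite[Lemmas 2.3 and 2.5, Proposition 2.4, Corollary 3.4]{SX26}. Orbits are counted by weighting each pair by its stabiliser order $r$, and $r\leq2(r-1)$ when $r>1$. This gives (c).

\subsection{Counting extensions}

Let $X$ be an $\F_pG$-module. Restriction to a Sylow $p$-subgroup is injective on cohomology, so $h^1(G,X)\leq v_p(G)\dim X$. For $A\trianglelefteq G$, the Lyndon--Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:lhs}
h^2(G,X)\leq h^2(G/A,X^A)+h^1(G/A,H^1(A,X))+\dim\mathrm{res}_AH^2(G,X).
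\end{equation}
Suppose $A$ acts trivially on $X$. Then the kernel of inflation $H^2(G/A,X)\to H^2(G,X)$ has dimension at most $v_p(A)\dim X$. If also $A$ is an elementary abelian $p$-group and $L\leq G$ is a $p'$-group, then universal coefficients give
\begin{equation}\label{eq:uct}
\dim H^2(A,X)^L=\hom_L(A\oplus\Lambda^2A,X).
\end{equation}

For $S\leq G$, let $\kappa(G,S,X)$ be the dimension of the kernel of restriction $H^2(G,X)\to H^2(S,X)$. As in \cite{Lub01}, we count groups as quotients of a fixed group, one chief factor at a time.

\begin{lemma}\label{lem:step}
Let $\cF=S*Y$, where $S$ is finite with $v_p(S)\leq a$, and either $Y=F_r$, or $Y$ is a finite $p'$-group and $r=1$. Let $\bar G=\cF/\cN$ be finite, let $\bar S$ be the image of $S$, and let $M$ be an $\F_p\bar G$-module of dimension $k$. Then at most
\[
p^{(2a+r+1)k+\kappa(\bar G,\bar S,M)}
\]
normal subgroups $\cN'\leq\cN$ of $\cF$ have $\cN/\cN'\cong M$ as $\cF$-modules.
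\end{lemma}
\begin{proof}
Each $\cN'$ is the kernel of an element of $\Hom_\cF(\cN,M)$. Consider the exact sequence
\[
H^1(\cF,M)\to\Hom_\cF(\cN,M)\to H^2(\bar G,M)\to H^2(\cF,M).
\]
A $1$-cocycle of $\cF$ is a pair of cocycles of $S$ and $Y$, so $h^1(\cF,M)\leq(a+1+r)k$. A class that vanishes on $\cF$ vanishes on $S$. Such classes form a space of dimension at most $\kappa(\bar G,\bar S,M)+ak$.
\end{proof}

\subsection{An entropy inequality for $p$-groups}

We need two refinements of Theorem~\ref{thm:facts}~(a). Both follow by applying it to random subgroups.

\begin{lemma}\label{lem:entropy}
Let $\cU$ be a non-empty set of pairwise non-isomorphic groups of order $p^u$. Suppose each $U\in\cU$ has a chosen normal subgroup $K$ of order $p^m$ with $U/K$ abelian. Suppose that at most $p^\beta$ members share the same $K$, $U/K$ and outer action $U/K\to\Out(K)$, up to isomorphism. Then, for $0<\rho\leq1$,
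\[
\rho\log_p|\cU|-\rho(1-\rho)\beta\leq\tfrac2{27}\big(m+\rho(u-m)\big)^3+O(u^{5/2}).
\]
\end{lemma}
\begin{proof}
Losing a factor $2^u$, we may assume that $U/K\cong\prod_i\Z_{p^{b_i}}$ for fixed $b_i$. In each $U$, choose lifts $g_i$ of the standard generators. Choose also generators of $K$ along a composition series, and write the elements of $K$ in the resulting normal form. Let $Z$ be the power-commutator presentation of $K$. Let $Y_i$ record the element $g_i^{p^{b_i}}$ and the action of $g_i$ on $K$, and let $X_{ij}=[g_i,g_j]$. These data determine $U$. They take at most $p^{m^3}$, $p^{m^2+m}$ and $p^m$ values respectively.

At most $\sqrt u$ indices have $b_i>\sqrt u$. Losing a factor $p^{O(u^{5/2})}$, we may assume that all $Y_i$ and $X_{ij}$ involving these indices are constant on $\cU$. Choose $U\in\cU$ uniformly, and let $\Ent$ denote entropy to base $p$. Then
\[
\log_p|\cU|=\Ent(Z,Y)+\Ent(X\mid Z,Y),\qquad\Ent(X\mid Z,Y)\leq\beta.
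\]
Let $I$ contain each remaining index independently with probability $\rho$. Let $Y_I$ and $X_I$ consist of the variables with all indices in $I$. Shearer's inequality \cite{CGFS86}, applied to $Y$ and then to $X$, gives
\[
\mathbb E_I\,\Ent(Z,Y_I,X_I)\geq\rho\,\Ent(Z,Y)+\rho^2\,\Ent(X\mid Z,Y)\geq\rho\log_p|\cU|-\rho(1-\rho)\beta.
\]

The subgroup $\langle K,g_i:i\in I\rangle$ has order $p^s$, where $s=m+\sum_{i\in I}b_i$. This group, with a list of at most $u$ of its elements, determines $(Z,Y_I,X_I)$. So $\Ent(Z,Y_I,X_I)\leq\frac2{27}s^3+O(u^{5/2})$. Finally, $s$ lies in $[0,u]$, has mean at most $m+\rho(u-m)$, and has variance at most $u^{3/2}$. Hence $\mathbb Es^3\leq(m+\rho(u-m))^3+3u^{5/2}$.
\end{proof}

\begin{corollary}\label{cor:abelianisation}
Let $x$ be an integer with $\frac23u\leq x\leq u$. At most $p^{\frac12x^2(u-x)+O(u^{17/6})}$ groups $U$ of order $p^u$ have $|U:U'|\geq p^x$.
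\end{corollary}
\begin{proof}
Choose $K\geq U'$ of order $p^m$, where $m=u-x$. If $m\leq u^{5/6}$, the data $(Z,Y,X)$ take $p^{O(u^{17/6})}$ values. Otherwise apply Lemma~\ref{lem:entropy} with $\beta=\log_p|\cU|$ and $\rho=2m/x$. It gives $\rho^2\log_p|\cU|\leq2m^3+O(u^{5/2})$.
\end{proof}

\section{The number of groups of a given order}\label{sec:count}

\subsection{From finite groups to soluble groups}

Let $f_{\rm sol}(n)$ count the soluble groups of order $n$. We reconstruct a group from a soluble subgroup, which is found as in \cite{AG82}.

\begin{lemma}\label{lem:subgroup}
Fix a chief series of $G$. Suppose each non-abelian composition factor $T$ of $G$ is generated by $s$ Sylow $r(T)$-subgroups. Then $G$ is generated by $s$ conjugates of a subgroup $S$ which covers each abelian factor of the series, and meets each non-abelian factor $T^j$ in the normaliser of a Sylow $r(T)$-subgroup.
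\end{lemma}
\begin{proof}
Let $A$ be the lowest factor, and let $\tilde S/A$ and $g_1A,\dots,g_sA$ be the subgroup and conjugating elements given by induction. If $A$ is abelian, take $S=\tilde S$. If $A=T^j$, take $S=N_{\tilde S}(R)$ for a Sylow $r(T)$-subgroup $R$ of $A$. Then $SA=\tilde S$ by the Frattini argument. Multiplying the $g_i$ by elements of $A$, we can arrange that the groups $R^{g_i}$ generate $A$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Suppose $S\leq G$ covers the abelian factors of a chief series, and $G=\langle S,g_1,\dots,g_s\rangle$. If $M$ is an irreducible $\F_pG$-module of dimension $k$, then $\kappa(G,S,M)\leq(s+20)\,v_p(G)\,k$.
\end{lemma}
\begin{proof}
We use induction on $|G|$. Let $A$ be the lowest factor, $a=v_p(G)$ and $b=v_p(A)$. If $b=0$, then either $H^2(G,M)=0$, or $A$ acts trivially and we may pass to $G/A$ without changing $\kappa$. So let $b\geq1$.

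Suppose $A$ acts non-trivially. Then $A$ is non-abelian and $M^A=0$. For each irreducible summand $X$ of $M|_A$, some simple factor $T$ of $A$ has $X^T=0$. As $T$ is $2$-generated, $h^1(A,X)\leq h^1(T,X)\leq\dim X$. By \eqref{eq:lhs} and Theorem~\ref{thm:facts}~(d), $h^2(A,X)\leq(a+18)\dim X$. A second use of \eqref{eq:lhs} gives $h^2(G,M)\leq(2a+18)k\leq20ak$.

Suppose $A$ acts trivially, and let $\mathcal K$ be the kernel of restriction to $S$. The classes in $\mathcal K$ inflated from $G/A$ form a subspace $\mathcal K_0$ of dimension at most $\kappa(G/A,SA/A,M)+bk$. If $A$ is non-abelian, then $H^1(A,M)=0$. So $\mathcal K/\mathcal K_0$ embeds in $H^2(A,M)$, which has dimension at most $18bk$. If $A$ is abelian, then $A\leq S$, so $\mathcal K/\mathcal K_0$ embeds in the kernel of
\[
H^1(G/A,A^*\otimes M)\to H^1(S/A,A^*\otimes M).
\]
A cocycle vanishing on $S$ is determined by its values on the $g_i$, so this kernel has dimension at most $sbk$.
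\end{proof}

\begin{proposition}\label{prop:soluble}
For $n\geq3$, we have $f(n)\leq\exp\big(O(\sigma_2+\mu^2\log\log n)\big)\max_{n'\mid n}f_{\rm sol}(n')$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:subgroup} with $r(T)=2$ and $s=2$. The subgroup $S$ is soluble by the odd order theorem. Fix $|S|$ and the sequence of chief factors of $G$ as abstract groups, in $n^{O(1)}$ ways, and then fix $S$. Now $G$ is a quotient of $\cF=S*F_2$. We choose the preimages $\cF=\cN_0>\cN_1>\cdots$ of the terms of the chief series in turn.

Suppose $\cN_i/\cN_{i+1}$ is abelian of order $p^k$. As $S$ covers it, its module structure is determined by a surjection $S\cap\cN_i\to\F_p^k$ and two matrices. With Lemmas~\ref{lem:step} and~\ref{lem:kernel}, this leaves $p^{O(a_pk)}$ choices for $\cN_{i+1}$.

Suppose $\cN_i/\cN_{i+1}=A=T^j$ is non-abelian. Then $\cN_{i+1}$ is the kernel of the action of $\cN_i$ on $A$, so it suffices to specify $\cF\to\Aut(A)$. First choose the images of the two free generators, the map $S\to\Out(A)$, and the Sylow $2$-subgroup $R$ with $S$ meeting $A$ in $N_A(R)$. The image $Y$ of $S$ in $\Aut(A)$ normalises $R$ and contains $N_A(R)$, so it is now determined. Next choose the image in $Y$ of a fixed Sylow basis of $S$. The Sylow $p$-subgroup in this basis has at most $a_p$ generators, and each now has at most $|A|_p$ possible images. By Theorem~\ref{thm:facts}~(b), the number of choices is at most
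\[
|A|^{O(1)}\,|\Out(A)|^{O(\mu)}\prod_p|A|_p^{a_p}.
\]
We have $\log|\Out(A)|=O(j\log\log n)$, and the numbers $j$ sum to at most $v_2(G)\leq\mu$. Multiplying over all factors gives the result.
\end{proof}

\subsection{Sylow subgroups of soluble groups}\label{subsec:trunk}

\paragraph{The setting.} Let $G$ be soluble with $|G|_p=p^a$. Let $L$ be a Hall $p'$-subgroup, and let $E$ be the direct sum of the $p$-factors of a chief series, so that $\dim E=a$. All $\F_pL$-modules are semisimple. Hence $\hom_L$ is symmetric, and additive on composition factors.

\begin{lemma}\label{lem:coprime}
For every $\F_pG$-module $X$,
\[
h^1(G,X)\leq\hom_L(E,X),\qquad h^2(G,X)\leq\hom_L(E\oplus(E\otimes E),X).
\]
\end{lemma}
\begin{proof}
We use induction on $|G|$. The left sides are subadditive, so we may take $X$ irreducible. Let $A$ be a minimal normal subgroup. If $A$ is a $p'$-group, then $H^i(G,X)=H^i(G/A,X^A)$. Otherwise $A$ acts trivially on $X$, and we write $E=E'\oplus A$. The first bound follows from inflation and restriction. The second follows from \eqref{eq:lhs} and \eqref{eq:uct}, since $h^1(G/A,A^*\otimes X)\leq\hom_L(E'\otimes A,X)$.
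\end{proof}

\begin{lemma}\label{lem:head}
For every $\F_pL$-module $Y$ we have $\sum_X\hom_L(Y,X)\leq\dim Y$, where $X$ runs over the irreducible $\F_pG$-modules. In particular, $X^L=0$ for every non-trivial such $X$.
\end{lemma}
\begin{proof}
The module $Z$ induced from $Y$ is projective of dimension $p^a\dim Y$, and the sum equals $\sum_X\hom_G(Z,X)$. Over $\bar\F_p$, the module $\bigoplus X$ contains each simple module once. So the sum is the number of indecomposable summands of $Z\otimes\bar\F_p$. Each of these has dimension divisible by $p^a$. For the last claim take $Y$ trivial.
\end{proof}

\paragraph{The trunk.} Fix an integer $D\geq2$. Call a type \emph{frequent} if it occurs more than $a/D$ times in $E$. The dimensions of the frequent types sum to less than $D$. Let $C$ be their common centraliser in $G$. Call a $p$-chief factor \emph{plain} if $C$ centralises it, and \emph{eccentric} otherwise. Write $E=E_0\oplus E_1$ for the plain and eccentric parts, and let $j=\dim E_1$. No eccentric type is frequent, so Lemma~\ref{lem:head} gives
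\begin{equation}\label{eq:rare}
\hom_L(Y,E_1)\leq\frac aD\dim Y\quad\text{for every $\F_pL$-module $Y$.}
\end{equation}

Let $L_0=L\cap C$. It acts trivially on $E_0$. It has no non-zero fixed vector on $E_1$, by Clifford's theorem and Lemma~\ref{lem:head} applied to $C$. Following P. Hall's theory of relative system normalisers, let $N=N_G(L_0)$. We call a Sylow $p$-subgroup $Q$ of $N$ the \emph{trunk} of $G$ at $p$.

By conjugacy of Hall subgroups, the image of $N$ in any quotient of $G$ is the normaliser of the image of $L_0$. This normaliser meets a minimal normal $p$-subgroup $A$ in $C_A(L_0)$. Therefore $N$ covers the plain factors and avoids the eccentric ones, and $|Q|=p^{a-j}$. We now show that the trunk nearly determines the Sylow subgroup.

\begin{proposition}\label{prop:trunk}
Let $Q$ be a group of order $p^{a-j}$. As $G$ runs over the soluble groups with $|G|_p=p^a$ and trunk isomorphic to $Q$, there are at most
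\[
p^{3ja^2/D+O(a^2)}
\]
possibilities for $G/O_{p'}(G)$, and hence for the Sylow $p$-subgroup of $G$.
\end{proposition}
\begin{proof}
Factoring out $O_{p'}(G)$ changes neither $E$ nor the trunk, so assume $O_{p'}(G)=1$. Then $O=O_p(G)$ is the kernel of the action on $E$. By Theorem~\ref{thm:facts}~(c), $G$ is generated by $3a$ elements. So $G$ is a quotient of $\cF=Q*F_{3a}$, with $Q$ mapping onto the trunk.

Take a chief series through $O$, and first specify the action of $\cF$ on $E$. For a factor of dimension $k$, choose a maximal soluble subgroup of $\GL(k,p)$ containing the image of $G$. This subgroup is irreducible, so it has order at most $p^{9k/4}$. Then choose the images in it of at most $4a$ generators of $\cF$. Altogether there are $p^{O(a^2)}$ choices. They determine $G/O$ as a quotient of $\cF$, the modules $E_0$ and $E_1$, and the action of $L$ up to conjugacy.

Now descend through $O$. Let $\bar G$ be the quotient already constructed, and let $M$ be the next factor, of dimension $k$. By Lemma~\ref{lem:step} there are $p^{O(ak)+\kappa_M}$ ways to continue, where $\kappa_M=\kappa(\bar G,\bar Q,M)=\kappa(\bar G,\bar N,M)$. We bound $\kappa_M$ in terms of the data already specified.

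\emph{Eccentric factors.} By Lemma~\ref{lem:coprime}, $\kappa_M\leq ak+\hom_L(E\otimes E,M)$. The action of $L_0$ shows that $E_0\otimes E_0$ contributes nothing, and the rest of $E\otimes E$ has dimension at most $2ja$. By \eqref{eq:rare}, these bounds sum to at most $a^2+2ja^2/D$.

\emph{Plain factors.} Let $R=O^p(\bar C)$. This group acts trivially on $M$ and has no non-trivial $p$-quotient, so $H^1(R,M)=0$. Hence the classes in $H^2(\bar G,M)$ vanishing on $R$ are inflated from $\bar G/R$. The Frattini argument gives $\bar G=R\bar N$. So the inflated classes vanishing on $\bar N$ form a space of dimension at most $ak$, and
\[
\kappa_M\leq ak+h^2(R\bar L,M).
\]
To bound the last term, factor out the $\bar G$-chief factors $A$ of $R$ from the bottom, using \eqref{eq:lhs} each time. At the end a $p'$-group remains. There are three kinds of step.
\begin{itemize}
\item A $p'$-factor $A$ contributes nothing.
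\item An eccentric factor $A$ contributes at most $k\dim A+\hom_L(E\otimes A,M)$, by Lemma~\ref{lem:coprime} and \eqref{eq:uct}.
\item A plain factor $A$ contributes at most $k\dim A$. Indeed, $R$ acts trivially on $A^*\otimes M$ and has $p'$-index, so the middle term of \eqref{eq:lhs} vanishes. In any extension by $M$, commutation with a lift of an element of $A$ defines a homomorphism $R\to M$, which must be trivial. So the preimage of $A$ is abelian, and restriction to $A$ lands in $\mathrm{Ext}(A,M)$.
\end{itemize}
The action of $L_0$ gives $\hom_L(E_0\otimes E_1,M)=0$. Therefore $\kappa_M\leq2ak+\hom_L(E_1\otimes E_1,M)$. By \eqref{eq:rare}, these bounds sum to at most
\[
2a^2+\hom_L(E_1^*\otimes E_0,E_1)\leq2a^2+ja^2/D.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:order}}\label{subsec:main}

Put $\Delta=\sum_pW_\va(p,a_p)$. We first note that
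\begin{equation}\label{eq:compare}
\Psi(n)\leq\sigma_3+\Delta=O(\Psi(n)+\log n).
\end{equation}
The inequality is clear. Taking $d_p=\lceil2a_p/3\rceil$ and $t_p=0$ shows that $\sigma_3=O(\Psi(n)+\log n)$. Now set either $d_p=a_p$ or $t_p=a_p$, by an independent fair coin for each $p$. Use the integers $e_i$ that attain $W_\va(p,a_p)$, and take expectations. As $p\nmid p^e-1$, this gives $\Psi(n)\geq\Delta/4$.

\paragraph{The parameters of a soluble group.} Fix an integer $D\geq2$. Call a prime $p$ \emph{large} if $a_p\geq D^6$, and \emph{small} otherwise. Let $G$ be soluble of order $n$. For large $p$ we use the notions of Section~\ref{subsec:trunk}. For small $p$ we declare all $p$-chief factors eccentric.

Let $t_p$ be the sum of the dimensions of the distinct eccentric types at $p$, and let $u_p=a_p-t_p$. For small $p$, put $d_p=u_p$. For large $p$, let $d_p$ be the least integer $d\geq\frac23u_p$ such that $|U:U'|\leq p^d$ for every subgroup $U$ of index at most $a_p$ in the trunk. The trunk has order at most $p^{u_p}$, so $\frac23u_p\leq d_p\leq u_p$ in both cases. Put $m_p=u_p-d_p$.

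\begin{proposition}\label{prop:sylow}
For given $d_p$ and $m_p$, the number of possible Sylow $p$-subgroups of $G$ is at most $p^{\frac12d_p^2m_p+O(a_p^3/D+D^{12}a_p)}$.
\end{proposition}
\begin{proof}
We drop the subscripts. For small $p$, use $f(p^a)\leq p^{a^3}$. For large $p$ we have $a^{17/6}\leq a^3/D$. By Proposition~\ref{prop:trunk}, it suffices to show that there are $p^{\frac12d^2m+O(a^{17/6})}$ possible trunks.

If $d=\lceil2u/3\rceil$, this follows from Theorem~\ref{thm:facts}~(a). Otherwise the trunk has a subgroup $U$ of index at most $a$ with $|U:U'|=p^d$. Corollary~\ref{cor:abelianisation} bounds the number of possible $U$, once we add an elementary abelian direct factor to make the order $p^u$. The trunk is obtained from $U$ by at most $\log_2a$ extensions of index $p$, each of which can be made in $p^{O(a^2)}$ ways.
\end{proof}

\paragraph{Bounding the number of irreducible modules.} The same parameters control the representations of $G$.

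\begin{proposition}\label{prop:modules}
The number of irreducible $\F_pG$-modules of dimension $k$ is at most
\[
\exp\Big(W_\vd(p,k)+O\big(W_\va(p,k)/D+k^2\log p\log D\big)\Big).
\]
\end{proposition}
\begin{proof}
Let $M$ be such a module, let $H\leq\GL(k,p)$ be the image of $G$, and let $K$ be the preimage in $G$ of the $p'$-group $F(H)$. Let $M_0$ be an irreducible $K$-submodule of $M$, with endomorphism field $\F_{p^e}$. Then $e\mid k$ by Clifford's theorem. We fix $e$, in at most $k$ ways. If $q$ divides $|F(H)|$, then $Z(O_q(H))$ has no non-zero fixed vector on $M$ and acts on $M_0$ by scalars from $\F_{p^e}$. So $q\mid p^e-1$.

Let $\cT$ be the set of types of $G$-chief factors in $F(H)$. It has at most $k^2\log_2p$ members, drawn from a fixed set of at most $2w_\va(p,e)$ types. A set of size $y$ has at most $D^z(1+1/D)^y$ subsets of size at most $z$. So the choice of $\cT$ is covered by the error term, and we fix $\cT$.

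The subgroup $K$ is the common centraliser of the types in $\cT$, so it is now determined. The module $M$ is a quotient of the module induced from $M_0$. So each $M_0$ gives at most $|G:K|\leq p^{k^2}$ modules $M$, and it remains to count the $M_0$. Let $K_0\leq K$ be the smallest normal subgroup of $G$ such that all $G$-chief factors in $K/K_0$ have types in $\cT$. It acts trivially on $M_0$. If we delete one factor of each type from $K/K_0$, the remaining $q$-factors have total dimension at most $u_q$. Hence
\[
|K:K_0|\leq|F(H)|\prod_{q\mid p^e-1}q^{u_q}\leq p^{k^2}\exp\big(2w_\vd(p,e)\big).
\]
If $k\geq2e$, then $2w_\vd(p,e)\leq W_\vd(p,k)$ and we are done.

Suppose $k=e$. Then $M=M_0$ is one-dimensional over $\F_{p^k}$, so there are at most $|K:K'K_0|$ choices for $M_0$. The group $F(H)$ is cyclic, is self-centralising in $H$, and spans $\F_{p^k}$. So $G/K$ embeds in the Galois group, and $|G:K|\leq k$. Also $\cT$ contains at most one type for each prime $q$, and that type has dimension $1$. Let $q^b$ be the $q$-part of $|K:K'K_0|$. We claim that
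\[
b\leq d_q+a_q/D+k.
\]
If $q$ is small, then $b\leq u_q+1=d_q+1$. If $q$ is large, the claim is clear unless $a_q>k$ and the type is frequent. In that case the trunk $Q$ at $q$ covers the quotient of $K/K'K_0$ of order $q^b$. So $Q\cap K$ has an abelian quotient of order $q^b$. Its index in $Q$ is at most $k<a_q$, whence $b\leq d_q$.

Multiply the claim by $\log q$ and sum over $q\mid p^k-1$. This gives
\[
\log|K:K'K_0|\leq w_\vd(p,k)+w_\va(p,k)/D+k^2\log p.\qedhere
\]
\end{proof}

\paragraph{Assembling the group.} We now combine the two counts.

\begin{proposition}\label{prop:upper}
We have $\log f_{\rm sol}(n)\leq\Psi(n)+O\big((\sigma_3+\Delta)/D+D^{12}\log n\big)$.
\end{proposition}
\begin{proof}
Considering large and small primes separately shows that $\sigma_2\log D\leq\sigma_3/D+D^{12}\log n$. So factors $\exp O(\sigma_2\log D)$ may be ignored. Choose a chief series and a Sylow basis of $G$. We specify $G$ in four steps.

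\emph{Step 1.} Record the orders of the chief factors, which factors are plain, which are the highest occurrences of the eccentric types, and the numbers $d_p$. There are $n^{O(1)}$ possibilities, and all the parameters are now known.

\emph{Step 2.} Choose the Sylow subgroups $P_q$ using Proposition~\ref{prop:sylow}, and identify them with the members of the Sylow basis. A $G$-module is determined by the actions of the $P_q$ on it.

\emph{Step 3.} For each large $p$, specify the actions of all $P_q$ on the direct sum of the frequent types at $p$. This space has dimension less than $D$. Choose a maximal soluble linear group $\Gamma$ containing the image of $G$, and a Sylow basis $(\Gamma_q)$ of $\Gamma$ containing the images of the $P_q$. There are $p^{O(D^2)}$ ways to do so. There are at most $p^{D^2a_p}$ homomorphisms $P_p\to\Gamma_p$.

Let $q\neq p$ divide $|\Gamma|$, so that $q\mid p^e-1$ for some $e\leq D$. The kernel of $P_q\to\Gamma_q$ is determined by at most $D$ irreducible representations of $P_q$. By Theorem~\ref{thm:facts}~(c), the image is generated by $2D$ elements. So there are at most $|P_q|^D|\Gamma_q|^{2D}$ such homomorphisms. As $a_p\geq D^6$, the logarithm of the number of choices at $p$ is at most
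\[
D\sum_{e\leq D}w_\va(p,e)+O(a_p^2\log p)\leq W_\va(p,a_p)/D+O(a_p^2\log p).
\]

\emph{Step 4.} Descend the chief series, constructing each quotient $\bar G$ together with the maps $P_q\to\bar G$. Let the next factor $M$ have order $p^k$. We first choose its type.
\begin{itemize}
\item If $M$ is plain, it is an irreducible module for the linear group specified in Step 3. There are at most $p^{D^2}\leq p^{a_p}$ choices.
\item If its type has already occurred, there are at most $a_p$ choices.
\item Otherwise we use Proposition~\ref{prop:modules}. This applies because $\bar G$ is a quotient of a group with the recorded parameters.
\end{itemize}
The factors of the last kind have total dimension $t_p$, and $W_\vx(p,\cdot)$ is superadditive. So, up to the error term, their types can be chosen in $\exp W_\vd(p,t_p)$ ways.

Let $\bar L$ be the Hall $p'$-subgroup of $\bar G$ generated by the images of the $P_q$ with $q\neq p$. The corresponding subgroup of the next quotient maps isomorphically onto $\bar L$. So that quotient, together with its maps from the $P_q$, is determined by a normal subgroup of $P_p*\bar L$. Since $\kappa(\bar G,\bar P_p,M)=0$, Lemma~\ref{lem:step} leaves $p^{O(a_pk)}$ choices.

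The main terms of Steps 2 and 4 sum to $\sum_p\big(\frac12d_p^2m_p\log p+W_\vd(p,t_p)\big)\leq\Psi(n)$.
\end{proof}

\paragraph{The lower bound.} We let Higman's groups act on finite fields.

\begin{proposition}\label{prop:lower}
There are at least $\exp(\Psi(n)-O(\sigma_2))$ metabelian groups of order $n$.
\end{proposition}
\begin{proof}
Take numbers $d_p$, $m_p$, $t_p$ and $e_{p,i}$ attaining $\Psi(n)$. By increasing $m_p$ we may assume that $\sum_ie_{p,i}=t_p$. Let $P_p$ be a central extension of $\Z_p^{m_p}$ by $\Z_p^{d_p}$, in which the $d_p$ lifted generators have order $p$. Their commutators can be prescribed in $p^{m_p\binom{d_p}2}$ ways. Let $A_p=\bigoplus_i\F_{p^{e_{p,i}}}$. Let $\prod_qP_q$ act on each summand through an arbitrary homomorphism $\prod_q\Z_q^{d_q}\to\F_{p^{e_{p,i}}}^\times$. This gives $\exp(\Psi(n)-O(\sigma_2))$ presentations of metabelian groups $(\prod_pA_p)\rtimes(\prod_pP_p)$ of order $n$.

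The subgroups $A_pP_p$ form a Sylow basis, and each contains $a_p$ of the standard generators. The presentation is determined by the group and its list of standard generators. So each isomorphism class arises at most $n\prod_pp^{a_p^2}$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $n\geq3$. Clearly $\Psi(n')\leq\Psi(n)$ when $n'\mid n$. Both $\sigma_2$ and $\mu^2\log\log n$ are $O(\sigma_3^{2/3}\sigma_1^{1/3})$, and hence $O(\sigma_3/D+D^2\log n)$. By Propositions~\ref{prop:soluble}, \ref{prop:upper} and \ref{prop:lower}, together with \eqref{eq:compare}, both counts have logarithm
\[
\Psi(n)+O\big(\Psi(n)/D+D^{12}\log n\big).
\]
Take $D$ to be a sufficiently large constant multiple of $\lceil1/\epsilon\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
The number $W_\va(p,a_p)$ is at most $\max_{e\leq a_p}\frac{a_p}ew_\va(p,e)$, and at least half of it. Now apply \eqref{eq:compare} and Theorem~\ref{thm:main} with $\epsilon=\frac12$.
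\end{proof}

\section{Typical groups of a given order}\label{sec:typical}

In this section $\pi$ is fixed, all groups are $\pi$-groups, and constants may depend on $\pi$. Fix $p\in\pi$. Let $g_p(a,\gamma)$ be the number of groups $G$ with
\[
O_{p'}(G)=1,\qquad|G|_p=p^a,\qquad|G:O_p(G)|=\gamma.
\]
Thus $g_p(a,1)=f(p^a)$. Theorem~\ref{thm:nilpotent} will follow from an estimate at a single prime.

\begin{theorem}\label{thm:local}
There is $c>0$ such that $g_p(a,\gamma)\leq f(p^a)\,\gamma^{-ca^2}$ for all large $a$ and all $\gamma\geq2$.
\end{theorem}

Proposition~\ref{prop:large} proves this for $\gamma$ above a constant, and Proposition~\ref{prop:bounded} treats the finitely many remaining $\gamma$.

Since $a^3-(a-j)^3\geq ja^2$, Theorem~\ref{thm:recent}~(a) gives
\begin{equation}\label{eq:drop}
\sum_{b\leq a-j}f(p^b)\leq f(p^a)\,p^{-\frac2{27}ja^2+O(a^2)}.
\end{equation}
From now on, trunks and eccentric factors are those of Section~\ref{subsec:trunk} with $D=81$. Consider the soluble groups with $p$-part at most $p^a$ whose eccentric factors have total dimension $j$. By Proposition~\ref{prop:trunk} and \eqref{eq:drop}, the number of their Sylow $p$-subgroups, up to isomorphism, is at most
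\begin{equation}\label{eq:eccentric}
f(p^a)\,p^{-\frac1{27}ja^2+O(a^2)}.
\end{equation}

\subsection{The case of large index}

\begin{proposition}\label{prop:large}
There is $c>0$ such that $g_p(a,\gamma)\leq f(p^a)\,\gamma^{-ca^2}\,2^{O(a^2)}$ for all large $a$ and all $\gamma$.
\end{proposition}
\begin{proof}
Let $X$ be a group with $O_q(X)=1$. A Sylow $q$-subgroup of $X$ acts faithfully on the product of the chief factors inside $F^*(X)$. The Sylow $q$-subgroups of $\GL(b,r)$ for $r\in\pi\setminus\{q\}$, and of $\Aut(T^b)$ for $T$ non-abelian simple, have order $2^{O(b)}$. Hence $|X|_q\leq|F^*(X)|^{O(1)}\leq|X|_{q'}^{O(1)}$.

Let $G$ be counted by $g_p(a,\gamma)$, and let $O=O_p(G)$. Taking $X=G/O$ and $q=p$ gives $\gamma\leq|G|_{p'}^{O(1)}$. Write $F^*(G)=OJ$, where $J$ is the product of the $k$ components of $G$. As $O_{p'}(G)=1$, the group $Z(J)$ is a $p$-group and $p^k$ divides $|J/Z(J)|$. In particular $k\leq a$.

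For $q\neq p$, a Sylow $q$-subgroup of $G$ embeds in $\GL(a,p)\times\prod_T\Aut(T^a)$, and so in a fixed group of order $2^{O(a)}$. Thus $|G|=2^{O(a)}$. Moreover, the $q$-sections of all such $G$ fall into $2^{O(a^2)}$ isomorphism classes. Theorem~\ref{thm:pyber} now gives the following.
\begin{quote}
$(*)$ Consider groups with $p$-part at most $p^a$ whose other Sylow subgroups are among these sections. At most $2^{O(a^2)}$ of them have a given Sylow $p$-subgroup.
\end{quote}

\emph{Counting by components.} There are $2^{O(a^2)}$ choices for $J$. Given $B=G/J$ and the outer action $\psi:B\to\Out(J)$, there are at most $|H^2(B,Z(J))|$ possibilities for $G$. So it suffices to count triples $(B,\psi,\xi)$ with $\xi\in H^2(B,Z(J))$. The class $\xi$ defines an extension $G^*$ of $Z(J)$ by $B$, and $|G^*|_p\leq p^{a-k}$. The triple is recovered from $G^*$ by choosing the embedding of $Z(J)$, the identification of the quotient with $B$, and $\psi$. This can be done in $2^{O(a^2+ka\log a)}$ ways. By $(*)$ and \eqref{eq:drop}, the number of $G$ with $k$ components is at most
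\begin{equation}\label{eq:components}
f(p^a)\,p^{-\frac1{27}ka^2+O(a^2)}.
\end{equation}

\emph{Counting by a soluble subgroup.} Apply Lemma~\ref{lem:subgroup} to a chief series through $O$, choosing $r(T)\neq p$ and $s=O(1)$. Apply it again to the resulting subgroup, refining the induced series, and continue. The largest non-abelian composition factor shrinks each time. After $O(1)$ rounds we obtain a soluble subgroup $S$ covering the abelian factors of the original series. The group $G$ is generated by $S$ and $O(1)$ further elements. As $r(T)\neq p$, we also have $|G|_{p'}\leq|S|_{p'}^{O(1)}$.

We reconstruct $G$ from $S$ as in Proposition~\ref{prop:soluble}, but specify the action on each non-abelian factor by the images of $O(a)$ generators. This gives at most $2^{O(a^2)}\gamma^{O(a\log a)}$ groups for each $S$. Let $j$ be the total dimension of the eccentric $p$-factors of $S$. By $(*)$ and \eqref{eq:eccentric}, the number of $G$ with a given $j$ is at most
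\begin{equation}\label{eq:bysoluble}
f(p^a)\,p^{-\frac1{27}ja^2+O(a^2)}\,\gamma^{O(a\log a)}.
\end{equation}

\emph{Conclusion.} The group $S/O_{p',p}(S)$ acts faithfully on the sum of the frequent types and the eccentric factors of $S$. So it has order $2^{O(j+1)}$, by Theorem~\ref{thm:facts}~(c). As $O\leq S$, the group $O_{p'}(S)$ centralises $O$. It therefore acts faithfully on $J/Z(J)$, and has order $2^{O(k)}$. Consequently $\log\gamma=O(\log|S|_{p'})=O(j+k+1)$. The result follows by using \eqref{eq:components} when $k\geq j$ and \eqref{eq:bysoluble} otherwise.
\end{proof}

\subsection{The case of bounded index}

In \cite{BLQR25}, the automorphisms of bilinear maps that matter for counting are shown to be almost scalar. We need a version of this for arbitrary $p$-groups.

\begin{lemma}\label{lem:scalar}
Fix $\gamma$, $b$ and $\delta>0$. There is a constant $h$ such that, for large $a$, all but $f(p^a)p^{-ba^2}$ groups $P$ of order $p^a$ have the following properties. The space $V=P/\Phi(P)$ has dimension at least $a/2$. Every automorphism $\alpha$ of $p'$-order at most $\gamma$ has an eigenvalue $\lambda$ on $V$ of multiplicity at least $\dim V-\delta a$, and if $\lambda=1$ then $|P:C_P(\alpha)|\leq p^h$.
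\end{lemma}
\begin{proof}
Let $\eta>0$ be a small constant, with $42\eta\leq\min(\delta,1/81)$. By Theorem~\ref{thm:recent}~(b), we may fix $d=\dim V$ with $|d/a-\frac23|\leq\eta^2$. Put $m=a-d$ and $\Phi=\Phi(P)$. For $\alpha$ as in the statement, let $V'$ be the sum of the factors of an $\alpha$-invariant series of $\Phi$ with elementary abelian factors. Let $\beta(\alpha)=\hom_{\langle\alpha\rangle}(\Lambda^2V,V')$.

Let $\cU$ consist of the groups $P$ having some $\alpha$ with $\beta(\alpha)\leq(\frac2{27}-\eta)a^3$. Suppose $\Phi$ and the outer action of $V$ on it are given. Choose the order of $\alpha$ and its actions on $\Phi$ and $V$, in $p^{O(a^2)}$ ways. Then $P\rtimes\langle\alpha\rangle$ is an extension of $\Phi$ by $V\rtimes\langle\alpha\rangle$ with known outer action. By \eqref{eq:uct}, applied to the composition factors of $Z(\Phi)$, the number of these is at most
\[
|H^2(V\rtimes\langle\alpha\rangle,Z(\Phi))|\leq p^{\beta(\alpha)+a^2}.
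\]
So Lemma~\ref{lem:entropy} applies with $K=\Phi$ and $\beta=(\frac2{27}-\eta)a^3+O(a^2)$. Taking $\rho=1-\eta$, we obtain
\[
\frac{\log_p|\cU|}{a^3}\leq\eta\Big(\frac2{27}-\eta\Big)+\frac{2\,(1-\frac23\eta+\eta^3)^3}{27\,(1-\eta)}+o(1)=\frac2{27}-\frac{79}{81}\eta^2+O(\eta^3)+o(1).
\]
We may therefore discard $\cU$.

For the remaining groups, every $\alpha$ has $\beta(\alpha)\geq(1-14\eta)\frac12d^2m$, because $\frac12d^2m\leq\frac2{27}a^3$. Pick eigenvalues $\lambda_1,\lambda_2$ of $\alpha$ on $V$ and $\omega$ on $V'$, independently and uniformly, counting multiplicities. Then $\lambda_1\lambda_2=\omega$ with probability at least $1-14\eta$. Conditioning on $\lambda_2$ and $\omega$ shows that $\lambda_1$ takes some value $\lambda$ with probability at least $1-14\eta$. It follows that $\omega=\lambda^2$ with probability at least $1-42\eta$.

If $\lambda=1$, then $|P:C_P(\alpha)|=p^j$ with $j\leq a/81$. So only the trivial type is frequent in $P\rtimes\langle\alpha\rangle$, and the eccentric factors have total dimension $j$. By \eqref{eq:eccentric}, we may discard the groups with $j>h$ once $h$ is a large enough constant.
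\end{proof}

\begin{proposition}\label{prop:bounded}
For fixed $\gamma\geq2$, we have $g_p(a,\gamma)\leq f(p^a)\,2^{-\Omega(a^2)}$.
\end{proposition}
\begin{proof}
Here constants may depend on $\gamma$. Given $O=O_p(G)$, there are $2^{O(a^2)}$ possibilities for $G$. So we may assume that $O$ has the properties in Lemma~\ref{lem:scalar}, with $\delta=1/(4\gamma)$.

The dimensions of the irreducible $\F_p[G/O]$-modules sum to at most $\gamma$. So one of them, say $X$, occurs in $O/\Phi(O)$ more than $\delta\log_p|O|$ times. Each $p'$-element of $G$ must then act on $X$ as its scalar $\lambda$. The image of $G$ in $\GL(X)$ is therefore the direct product of a group of scalars and a $p$-group. The latter is trivial, as $X$ is irreducible. So $C=C_G(X)$ has a cyclic $p'$-quotient $G/C$.

Every $p'$-element of $C$ has $\lambda=1$, so it has boundedly many conjugates in $G$. There are at most $\gamma$ classes of $p'$-elements in $G$, since they correspond to those of $G/O$. By Dietzmann's lemma, the $p'$-elements of $C$ generate a subgroup $R=O^p(C)$ of order at most a constant $r$.

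Let $P$ be a Sylow $p$-subgroup of $G$, so that $C=RP$. By the Frattini argument, $G=RP\langle z\rangle$ for some $p'$-element $z$ normalising $P$. We claim that $P$ determines $G$ up to $2^{O(a)}$ possibilities. For $q\neq p$, the Sylow $q$-subgroups of $\Aut(P)$ embed in $\GL(a,p)$ and have order $2^{O(a)}$. Conjugate the primary parts of the automorphism induced by $z$, one at a time, into a Sylow subgroup of the centraliser of the earlier parts. This leaves $2^{O(a)}$ possibilities for $P\langle z\rangle$. The group $G$ is the quotient of $R\rtimes P\langle z\rangle$ by a subgroup of order at most $r$. The group $R$, the action on it, and this subgroup can be chosen in $2^{O(a)}$ ways. The claim follows.

Suppose that $\Aut(P)$ is a $p$-group, and that every element of $P\setminus\Phi(P)$ has more than $r$ conjugates in $P$. Then $P\cap R\leq\Phi(P)$. By Tate's theorem \cite[IV.4.7]{Hup67}, $R$ has a normal $p$-complement. As $R$ is generated by $p'$-elements and $O_{p'}(G)=1$, we get $R=1$. Then $G=P\times\langle z\rangle$, so $z=1$, contrary to $\gamma\geq2$.

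So $P$ fails one of these two conditions. By Theorem~\ref{thm:recent}~(c), at most $f(p^a)2^{-\Omega(a^2)}$ groups fail the first. Suppose $x\notin\Phi(P)$ has at most $r$ conjugates, and let $P_1$ be a maximal subgroup not containing $x$. Then $P$ is determined by $P_1$, the element $x^p$, and an automorphism of $P_1$ fixing a subgroup of index at most $r$ pointwise. By Theorem~\ref{thm:recent}~(a), this gives at most $f(p^{a-1})2^{O(a)}=f(p^a)p^{-\frac29a^2+O(a)}$ groups.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nilpotent}}

\paragraph{Below the threshold.} Let $|G|=n$. Put $G_p=G/O_{p'}(G)$, $\gamma_p=|G_p:O_p(G_p)|$ and $I=\prod_p\gamma_p$. Then $G$ embeds in $\prod_pG_p$, and $F(G)=\bigcap_pO_{p',p}(G)$ has index at most $I$.

We count the groups $G$ with given quotients $G_p$. The image of $O_p(G)$ lies in the factor $G_p$, where it is a normal $p$-subgroup $B_p$ of index at most $I$. There are $I^{O(\mu)}$ choices for these subgroups. The group $G$ is then determined by a subgroup of $\prod_pG_p/B_p$, and this subgroup has $\mu+1$ generators by Theorem~\ref{thm:facts}~(b). So there are at most $I^{b\mu}$ groups $G$, for a constant $b$. With $c$ as in Theorem~\ref{thm:local}, and $\nu$ large, we obtain
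\[
1\leq\frac{f(n)}{\prod_pf(p^{a_p})}\leq\prod_p\Big(1+\sum_{\gamma\geq2}\gamma^{b\mu-ca_p^2}\Big).
\]
Suppose $\mu\leq c'\nu^2$ for a small enough constant $c'$. Then $\nu\geq1/c'$ is large and $b\mu\leq c\nu^2/2$. So the right side is $1+O(2^{-c\nu^2/2})$, which proves (1).

\paragraph{Above the threshold.} Let $a_p=\nu$ and $a_q=\mu$, so that $p\neq q$. Let $e$ be the order of $p$ modulo $q$; we may assume that $\nu\geq e$. By Theorem~\ref{thm:recent}, at least half of the groups $Q$ of order $q^\mu$ need at least $\mu/2$ generators and have $\Aut(Q)$ acting trivially on $Q/\Phi(Q)$. Such a group has at least $q^{\mu/2-1}$ maximal subgroups $Q_0$, and they are all characteristic.

Let $Q$ act on $\F_{p^e}$ by scalars with kernel $Q_0$, and form
\[
G=(\F_{p^e}\rtimes Q)\times N,
\]
where $N$ is nilpotent of order $n/(p^eq^\mu)$. As $Q_0=O_q(G)$, the group $G$ determines the pair $(Q,Q_0)$ up to isomorphism. It determines $N$ by the Krull--Schmidt theorem. Therefore
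\[
\frac{f(n)}{\prod_{r\in\pi}f(r^{a_r})}\geq\frac12\,q^{\mu/2-1}\,\frac{f(p^{\nu-e})}{f(p^\nu)}\geq2^{\mu/2-O(\nu^2)}.
\]
This is at least $2^{\mu/4}$ when $\mu/\nu^2$ exceeds a constant, which proves (2). \qed

\begin{thebibliography}{GKKL07}
\small

\bibitem[AG82]{AG82} M. Aschbacher and R. Guralnick. Solvable generation of groups and Sylow subgroups of the lower central series. \emph{J. Algebra} 77 (1982).

\bibitem[BLQR25]{BLQR25} M. Bl\"aser, Y. Li, Y. Qiao and A. Rogovskyy. On average orders of automorphism groups of bilinear maps over finite fields. arXiv:2503.07299.

\bibitem[BNV07]{BNV07} S. R. Blackburn, P. M. Neumann and G. Venkataraman. \emph{Enumeration of Finite Groups}. Cambridge University Press, 2007.

\bibitem[CGFS86]{CGFS86} F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer. Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A} 43 (1986).

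\bibitem[DH92]{DH92} K. Doerk and T. Hawkes. \emph{Finite Soluble Groups}. De Gruyter, 1992.

\bibitem[DJ26]{DJ26} H. Dietrich and D. Jefferies. The number of groups of cubefree order. arXiv:2608.18815.

\bibitem[GKKL07]{GKKL07} R. M. Guralnick, W. M. Kantor, M. Kassabov and A. Lubotzky. Presentations of finite simple groups: profinite and cohomological aspects. \emph{Groups Geom. Dyn.} 1 (2007).

\bibitem[Gur86]{Gur86} R. M. Guralnick. Generation of simple groups. \emph{J. Algebra} 103 (1986).

\bibitem[Hig60]{Hig60} G. Higman. Enumerating $p$-groups. I: Inequalities. \emph{Proc. London Math. Soc.} 10 (1960).

\bibitem[H\"ol95]{Hol95} O. H\"older. Die Gruppen mit quadratfreier Ordnungszahl. \emph{Nachr. Ges. Wiss. G\"ottingen} (1895).

\bibitem[HP94]{HP94} H.-W. Henn and S. Priddy. $p$-nilpotence, classifying space indecomposability, and other properties of almost all finite groups. \emph{Comment. Math. Helv.} 69 (1994).

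\bibitem[Hup67]{Hup67} B. Huppert. \emph{Endliche Gruppen I}. Springer, 1967.

\bibitem[KR91]{KR91} L. G. Kov\'acs and G. R. Robinson. Generating finite completely reducible linear groups. \emph{Proc. Amer. Math. Soc.} 112 (1991).

\bibitem[LQ26]{LQ26} Y. Li and Y. Qiao. From almost tight $p$-group enumeration to $2$-group domination among finite groups. arXiv:2610.14509.

\bibitem[Lub01]{Lub01} A. Lubotzky. Enumerating boundedly generated finite groups. \emph{J. Algebra} 238 (2001).

\bibitem[P\'al82]{Pal82} P. P. P\'alfy. A polynomial bound for the orders of primitive solvable groups. \emph{J. Algebra} 77 (1982).

\bibitem[Pyb93]{Pyb93} L. Pyber. Enumerating finite groups of given order. \emph{Ann. of Math.} 137 (1993).

\bibitem[Sim65]{Sim65} C. C. Sims. Enumerating $p$-groups. \emph{Proc. London Math. Soc.} 15 (1965).

\bibitem[SX26]{SX26} N. Su and B. Xia. Almost all finite groups are $2$-groups of class two. arXiv:2610.11092.

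\bibitem[Wol82]{Wol82} T. R. Wolf. Solvable and nilpotent subgroups of $\GL(n,q^m)$. \emph{Canad. J. Math.} 34 (1982).

\end{thebibliography}

\end{document}
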